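# Bose–Einstein condensation for the spatially inhomogeneous Fokker–Planck equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the kinetic Fokker–Planck equation for bosons on $\mathbb T^3\times\mathbb R^3$. For every datum of finite mass and energy we construct global solutions, which may contain a condensate, and prove that they converge exponentially to the Bose–Einstein equilibrium of the same mass. If the mass is supercritical, a condensate is present at every point of space after a finite time, and its density converges uniformly to the excess mass. No symmetry, smallness, regularity or pointwise bound is assumed. We also prove the conjectured finite-time blow-up for every supercritical mass in every dimension $d\ge3$, and show that hypoelliptic smoothing fails.

## 1. Introduction

Consider

$$\partial_tf+p\cdot\nabla_xh(f)=\Delta_pf+\operatorname{div}_p\big(p\,h(f)\big),\qquad h(f)=f+f^2,\tag{1}$$

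for $x\in\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $p\in\mathbb R^d$. Write

$$r=|p|,\qquad M=e^{-r^2/2},\qquad F_\beta=\frac{\beta M}{1-\beta M}\quad(0\le\beta\le1),\qquad m_c=\int F_1\,dp .$$

For $d\ge3$ the critical mass $m_c$ is finite. The Bose–Einstein equilibrium of mass $m$ is

$$\mu^{(m)}=F_{\beta(m)}\,dx\,dp+(m-m_c)_+\,dx\,\delta_0(dp),\qquad \int F_{\beta(m)}\,dp=\min(m,m_c).$$

### Previous results

Neumann and Sparber [11] constructed smooth solutions of (1) near a smooth equilibrium and proved exponential relaxation. Arnold, Pirner and Toshpulatov [1] proved exponential relaxation for data with $F_{\beta_-}\le f_0\le F_{\beta_+}$, where $0<\beta_-\le\beta_+<1$, assuming that a sufficiently regular global solution exists. These hypotheses exclude condensation. The paper [1] records the conjecture that supercritical solutions blow up, and asks about global existence and hypoellipticity. Toshpulatov [13] has since proved well-posedness of entropy solutions for fermions, where $h(f)=f-f^2$.

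Condensation has been studied for solutions independent of $x$, that is, for the Kaniadakis–Quarati model. Toscani [12] proved blow-up for large mass, and for supercritical mass with small energy. Following work on a one-dimensional analogue [2], Hopf [5] continued solutions past blow-up by truncating $h$. For $d=3$ she proved convergence to equilibrium, without a rate, for radial data and for data lying above a radial supercritical datum. General non-radial data were left open [5, §1.1]. The obstacle was to exclude limits $F_\beta+c\,\delta_0$ with $\beta<1$ and $c>0$. The condensation theorems [4, 9, 10] for the Boltzmann–Nordheim equation also concern homogeneous radial solutions.

### New results

As in [5], we continue solutions by truncating $h$. We use the convex truncation

$$h_K(s)=s+s^2-(s-K)_+^2,\qquad K\ge1,$$

and, as in [13], a viscosity $\nu\in(0,1]$:

$$\partial_tf+p\cdot\nabla_xh_K(f)=\Delta_pf+\operatorname{div}_p\big(p\,h_K(f)\big)+\nu\Delta_xf.\tag{2}$$

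**Theorem A.** *Let $d=3$, and let $f_0\ge0$ have mass $m\in(0,\infty)$ and energy $E=\iint r^2f_0<\infty$. Let $K\to\infty$ and $\nu=\nu_K\to0$. Let $f^K$ solve (2) with data $0\le f_0^K\in C_c$ of mass $m$ such that $\iint(1+r^2)|f^K_0-f_0|\to0$. Along a subsequence, $f^K(t)$ converges narrowly to a measure $\mu_t$ for every $t\ge0$. Every such limit has the following properties.*

*(a) The curve $\mu_t$ is narrowly continuous, has mass $m$, and tends to $f_0$ in total variation as $t\downarrow0$. It has the form*

$$\mu_t=f(t,x,p)\,dx\,dp+c(t,x)\,dx\,\delta_0(dp),$$

*with $c(t,\cdot)$ continuous. On $\{t>0,\ p\ne0\}$, $f$ is an $L^2_{\rm loc}$ distributional solution of (1). The condensate is determined by the identity*

$$c(t,x)+\int f(t,x-p,p)\,dp=e^{t\Delta}\Big[\int f_0(\cdot-p,p)\,dp\Big](x).\tag{3}$$

*(b) There are $C,\lambda>0$, depending only on $m$, such that for all $t\ge1$*

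$$\operatorname*{ess\,sup}_{x}\Big(|c(t,x)-(m-m_c)_+|+\int|f(t,x-p,p)-F_{\beta(m)}(p)|\,dp\Big)\le C(1+E)e^{-\lambda t}.$$

*In particular, $\mu_t\to\mu^{(m)}$ exponentially in total variation. For all $m\ge m_c$ one can take $\lambda=1/12$.*

*(c) If $m>m_c$, then $c(t,x)\ge\frac12(m-m_c)$ for all $x$ and all $t\ge\max\big(1,\,12\log\frac{2C(1+E)}{m-m_c}\big)$.*

To our knowledge, this is the first proof of condensation from general data for a spatially inhomogeneous kinetic equation. For data independent of $x$ it answers the question in [5], with our truncation in place of the one used there. The exponential rate in the condensed regime is new even for homogeneous radial data.

The limit agrees with a regular solution as long as one exists (Section 6). We do not prove that it is independent of the subsequence afterwards, and we do not claim that $1/12$ is optimal.

The next two theorems involve no approximation scheme. The first proves the blow-up conjecture recorded in [1].

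**Theorem B.** *Let $d\ge3$. Let $0\le f\in C([0,T];L^1)\cap L^2((0,T)\times\mathbb T^d\times\mathbb R^d)$ be a distributional solution of (1) of mass $m>m_c$. Then*

$$T\le C(d,m)\iint\log(1+r^2)\,f(0).$$

*For $d=3$ one can take $C(3,m)=C/(m-m_c)$ with an absolute constant $C$.*

The second gives a negative answer to the hypoellipticity question in [1, 13]. Here *classical* means continuous, and $C^1$ in $(t,x)$ and $C^2$ in $p$ for $t>0$.

**Theorem C.** *Let $d\ge1$ and $h(f)=f+\kappa f^2$ with $\kappa=\pm1$. Let $0<F<F^+$ be two smooth equilibria of the form $\beta M/(1-\kappa\beta M)$. For every $T>0$ there is a smooth datum $F\le f_0\le F^+$ for which (1) has no bounded classical solution on $[0,T]$.*

### Method

The vector field $p\cdot(\nabla_x-\nabla_p)$ carries the whole nonlinearity of (1), and it annihilates $x+p$. The distribution of $x+p$ therefore solves the heat equation exactly. For the linear equation, the use of this variable goes back to Kramers [7].

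Here it bounds the condensate density and forces every solution exponentially close to the set $\{0\le f\le\bar G\}$, where $\bar G$ is a large equilibrium of (2). Within that set, radial test functions give exponential estimates, uniform in $K$, for the exchange of mass between gas and condensate. In the subcritical case we combine these with a truncated form of the hypocoercivity functional of [3, 6, 1].

## 2. The regularized equation

In Sections 2–6 we take $d=3$. Constants $C$ do not depend on $K$ or $\nu$ unless stated. The symbol $o(1)$ refers to $K\to\infty$, uniformly in $\nu\in(0,1]$ and on bounded time intervals. Put

$$\gamma=2K+1,\qquad M_\gamma=(\gamma/2\pi)^{3/2}e^{-\gamma r^2/2},\qquad N[u](y)=\int u(y-p,p)\,dp .$$

The function $h_K$ is convex, and $h_K'(s)=\min(1+2s,\gamma)$.

### Solutions and comparison

Positive radial solutions of $G'=-r\,h_K(G)$ are steady states of (2). They are strictly ordered by $G(0)$ and satisfy $G(0)e^{-\gamma r^2/2}\le G\le G(0)M$. Hence there is exactly one of each mass $s>0$, which we call $G_s$. If $s<m_c$ and $K$ is large, then $G_s=F_{\beta(s)}$.

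We only solve (2) for continuous data lying between $0$ and some $G_s$. Standard uniformly parabolic theory [8] applies: solve the Dirichlet problem on $\{r<R\}$, compare with $0$ and $G_s$, and let $R\to\infty$. The solution is global, continuous, classical for $t>0$, and lies between $0$ and $G_s$. Interior estimates on cylinders of radius $(1+r)^{-1}$ bound $\partial_tf$, $\nabla f$ and $\nabla^2f$ by a multiple of $(1+r)^2M$, locally uniformly in $t>0$, for fixed $K,\nu,s$. This justifies the integrations by parts below.

For two solutions $f,g$, put $w=(f-g)_+$ and $a=\frac{h_K(f)-h_K(g)}{f-g}\in[1,\gamma]$. Kato's inequality gives

$$\partial_tw+p\cdot\nabla_x(aw)\le\Delta_pw+\operatorname{div}_p(p\,aw)+\nu\Delta_xw .$$

Thus (2) preserves order and contracts $L^1$. It also conserves mass. For radial $0\le\phi\in C^{1,1}_{\rm loc}$ with polynomially bounded derivatives,

$$\frac d{dt}\iint\phi\,w\le\iint(\Delta\phi-ar\phi')\,w.\tag{4}$$

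For a test function $\varphi(x+p)$ the terms containing $a$ cancel. Therefore

$$N[f(t)]=e^{(1+\nu)t\Delta}N[f(0)],\qquad N\big[|f-g|(t)\big]\le e^{(1+\nu)t\Delta}N\big[|f-g|(0)\big].\tag{5}$$

We will use that the heat kernel of $\mathbb T^3$ is at most $2$ at times $t\ge1/2$. Finally,

$$\iint r^2f(t)+2\int_0^t\!\!\iint r^2h_K(f)=\iint r^2f(0)+6t\iint f(0).\tag{6}$$

### Supercritical equilibria

**Lemma 1.** *Fix $s>m_c$ and put $\rho=K^{-2/5}$. For large $K$:*

1. *$G_s\ge\min(K,F_1)$ everywhere, and $G_s\ge\frac12(s-m_c)M_\gamma$ for $r\le2\gamma^{-1/2}$.*
2. *$\{G_s>K\}$ is a ball of radius $O(\sqrt{\log K/K})=o(\rho)$.*
3. *$G_s/F_1\to1$ uniformly on $\{r\ge\rho\}$, and $\int_{r<\rho}|G_s-(s-m_c)M_\gamma|\,dp\to0$.*

*Proof.* Let $A$ range over a compact subset of $(0,\infty)$. Let $G$ be the equilibrium with $G(0)=K^2/\gamma+AM_\gamma(0)$. Since $h_K(u)=\gamma u-K^2$ for $u\ge K$, we have $G=K^2/\gamma+AM_\gamma$ up to the radius $r_K$ at which $G=K$. This radius satisfies $\gamma r_K^2=\log K+O(1)$. For $r\ge r_K$,

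$$G=\frac1{e^{r^2/2-\theta}-1},\qquad 0<\theta=\frac{r_K^2}2-\log\Big(1+\frac1K\Big)=O\Big(\frac{\log K}K\Big).$$

So $G\ge F_1$ there. Since $\theta/\rho^2\to0$, we have $G/F_1\to1$ uniformly on $\{r\ge\rho\}$. Also $|G-AM_\gamma|\le K$ everywhere, and $K\rho^3\to0$.

The mass of $G$ is therefore $m_c+A+o(1)$. By monotonicity, $G_s$ corresponds to $A=s-m_c+o(1)$, and all the claims follow. ∎

### Radial test functions

**Lemma 2.** *Let $\Gamma>0$ be radial, with $\Gamma'=-r\alpha\Gamma$ for a continuous function $\alpha$ with values in $[1,\gamma]$. Suppose that $\int\Gamma\,dp\le A$ and that $r^2\Gamma\ge\delta>0$ on $[K^{-1/2},1]$. Then*

$$\psi_\Gamma(r)=\frac1{r^2\Gamma(r)}\int_0^r\Gamma(\sigma)\sigma^2d\sigma$$

*satisfies $\psi_\Gamma'+\frac2r\psi_\Gamma-\alpha r\psi_\Gamma=1$, and $0\le\psi_\Gamma\le C(A,\delta)$ on $[0,1]$. Its primitive is a $C^{1,1}_{\rm loc}$ function of $p$.*

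*Proof.* The equation follows by differentiation. For $r\le K^{-1/2}$ we have $\Gamma(0)\le e^{3/2}\Gamma(r)$, so $\psi_\Gamma\le Cr$. Together with the equation, this gives the regularity. For $K^{-1/2}\le r\le1$ we have $\psi_\Gamma\le A/(4\pi\delta)$. ∎

### The part above level $K$

Put $v=(f-K)_+$. Kato's inequality gives $\partial_tv\le Lv+3h(K)\mathbf 1_{f>K}$, where

$$Lv=\Delta_pv+\nu\Delta_xv+\gamma\operatorname{div}_p(pv)-\gamma p\cdot\nabla_xv$$

is linear. Hence, for $0<\tau\le t$,

$$v(t)\le e^{\tau L}v(t-\tau)+3h(K)\int_0^\tau e^{\sigma L}\mathbf 1_{f(t-\sigma)>K}\,d\sigma.\tag{7}$$

The semigroup $e^{\tau L}$ is positive, conserves mass, and has norm $e^{3\gamma\tau}$ on $L^\infty$. In the variables $(y,p)=(x+p,p)$ it is the forward semigroup of

$$dY=\sqrt2\,dB+\sqrt{2\nu}\,dB',\qquad dP=-\gamma P\,dt+\sqrt2\,dB,$$

where $B,B'$ are independent Brownian motions. Before periodization, its kernel from $(y_0,p_0)$ is Gaussian with mean $(y_0,e^{-\gamma\tau}p_0)$. The three pairs $(Y_i,P_i)$ are independent, each with covariance matrix

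$$\frac1\gamma\begin{pmatrix}2(1+\nu)\gamma\tau&2(1-e^{-\gamma\tau})\\2(1-e^{-\gamma\tau})&1-e^{-2\gamma\tau}\end{pmatrix}.\tag{8}$$

## 3. Attraction to an order interval

**Proposition 3.** *For every $m>0$ there is $\bar m>m+m_c+1$ such that, for large $K$, every solution of (2) of mass $m$ satisfies*

$$\|(f(t)-G_{\bar m})_+\|_1\le C(m)\Big(1+\iint r^2f(0)\Big)e^{-2t/5},\qquad t\ge1.$$

*Proof.* Take $\tau=1/\gamma$. The matrix in (8), without the factor $1/\gamma$, then has bounded entries and determinant greater than $0.1$. So the kernel is at most $C\gamma^3e^{-\gamma|y-y_0|^2/C}$, and

$$\|e^{L/\gamma}u\|_\infty\le C\gamma^{3/2}\|N[u]\|_\infty\qquad(u\ge0).$$

By (5), $N[f(t)]\le2m$ for $t\ge1/2$. Thus (7) gives, for $t\ge1$,

$$f(t)\le K+Cm\gamma^{3/2}+Ch(K)/\gamma\le C_0(1+m)\gamma^{3/2}.$$

By Lemma 1(1), we can choose $\bar m$, depending only on $m$, so that $G_{\bar m}$ exceeds this bound on $\{r\le2\gamma^{-1/2}\}$.

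Let $w=(f-G_{\bar m})_+$ and $t\ge1$. Where $w>0$ we have $\gamma r^2>4$. By convexity and Lemma 1(1), we also have there

$$a\ge h_K'(G_{\bar m})\ge\min(\gamma,1+2F_1).$$

Since $1+2F_1=\coth(r^2/4)\ge4/r^2$, it follows that $ar^2\ge\max(4,r^2)$. For $\phi=1+r^2$ this gives

$$\Delta\phi-ar\phi'\le6-2\max(4,r^2)\le-\tfrac25\phi\qquad\text{on }\{w>0\}.$$

Apply (4) from time $1$, and bound $\iint\phi\,w(1)$ by (6). ∎

In the next two sections we fix $\bar m>m_c$ and write $\bar G=G_{\bar m}$.

## 4. Supercritical mass

**Proposition 4.** *Fix $s\in(m_c,\bar m]$ and put $c_*=s-m_c$. For each $K$, let $f$ be a solution of (2) of mass $s$ with $0\le f\le\bar G$. Then, for every $t\ge1$,*

$$\limsup_{K\to\infty}\|f(t)-G_s\|_1\le C(\bar m)\,c_*^{-1/2}e^{-t/4}.$$

*Proof.* Write $G=G_s$, $w=(G-f)_+$ and $v=(f-K)_+$. Let $\rho=K^{-2/5}$. As the masses agree, $\|f-G\|_1=2\|w\|_1$.

**Step 1: $v$ is nearly Gaussian in $p$.** We claim that

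$$\varepsilon_K(t):=\big\|v(t)-N[v(t)](x+p)\,M_\gamma(p)\big\|_1\longrightarrow0\quad\text{in }L^1(0,T)\text{ for every }T.$$

Take $\tau=K^{-3/4}$. By Lemma 1(2) for $\bar G$, the function $v$ is supported in $\{r\le1\}$, and the last term of (7) has $L^1$ norm at most

$$C\tau K^2(\log K/K)^{3/2}=o(1).$$

Since $\gamma\tau\ge K^{1/4}$, formula (8) shows that the Gaussian vector

$$\Big(\frac{Y_\tau-y_0}{\sqrt{2(1+\nu)\tau}},\ \sqrt\gamma\,P_\tau\Big)$$

has mean $o(1)$ and covariance $\mathrm{Id}+o(1)$, uniformly for $|p_0|\le1$. Its law therefore converges in total variation to the standard Gaussian. With $b=e^{(1+\nu)\tau\Delta}N[v(t-\tau)]$, we conclude from (7) that

$$\big\|\big(v(t)-b(x+p)M_\gamma\big)_+\big\|_1=o(1)\qquad(t\ge\tau).$$

The identity $|u|=2u_+-u$ then gives

$$\|v(t)-b(x+p)M_\gamma\|_1\le o(1)+\|v(t-\tau)\|_1-\|v(t)\|_1 .$$

The integral of the right side over $[\tau,T]$ is at most $o(1)+\bar m\tau$. Applying $N$ shows that $\|N[v(t)]-b\|_1$ is no larger than the left side. Since $\varepsilon_K\le2\bar m$ on $[0,\tau]$, the claim follows.

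**Step 2: the deficit near $p=0$.** By Lemma 1(3),

$$N[f-v]\le\int\min(\bar G,K)\,dp\le m_c+o(1).$$

Since $0\le N[f(0)]\le\bar m$, (5) gives $\|N[f(t)]-s\|_1\le\bar me^{-t}$. Therefore $\|(c_*-N[v])_+\|_1\le\bar me^{-t}+o(1)$. As $f\ge v$,

$$w\le|G-c_*M_\gamma|+\big(c_*-N[v](x+p)\big)_+M_\gamma+\big|N[v](x+p)M_\gamma-v\big|.$$

Using Lemma 1(3) again, we obtain

$$\omega(t):=\iint_{r<\rho}w\le\bar me^{-t}+\varepsilon_K(t)+o(1).\tag{9}$$

**Step 3: the deficit elsewhere.** Convexity gives $a\ge h_K(G)/G$ on $\{w>0\}$. Lemma 2 applies to $\Gamma=G$ with $\alpha=h_K(G)/G$, because $r^2\min(K,F_1)\ge1$ on $[K^{-1/2},1]$. Since $r^2F_1\to2$ as $r\to0$, Lemma 1(3) gives $\psi_G(\rho)\to c_*/(8\pi)$. Define

$$\phi(0)=0,\qquad\phi'=\psi_G/\psi_G(\rho)\ \text{ on }[0,\rho],\qquad\phi'=1\ \text{ on }[\rho,\infty).$$

Then $\phi=r+o(1)$ uniformly.

On $\{w>0,\ r<\rho\}$, Lemma 2 gives $\Delta\phi-ar\phi'\le1/\psi_G(\rho)$. On $\{w>0,\ r>\rho\}$ we have $F_1\le G\le K$, so

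$$a\ge1+F_1\ge\frac12+\frac2{r^2},\qquad\Delta\phi-ar\phi'=\frac2r-ar\le-\frac r2.$$

By (4), $Z=\iint\phi\,w$ satisfies

$$Z'\le-\tfrac12Z+\frac{8\pi}{c_*}\,\omega+o(1),\qquad Z(0)\le\int rF_1\,dp+o(1).$$

Together with (9), this yields $Z(t)\le Cc_*^{-1}e^{-t/2}+o(1)$.

For any fixed $R>0$, the bounds $w\le G$ and $F_1\le2/r^2$ give

$$\|w\|_1\le\omega+8\pi R+Z/R+o(1).$$

The left side is nonincreasing in time. Average over $[t-1,t]$ and choose $R=c_*^{-1/2}e^{-t/4}$. ∎

## 5. Subcritical mass

**Proposition 5.** *Fix $s\in(0,m_c)$. There are $C,\lambda_0>0$, depending only on $s$ and $\bar m$, such that for large $K$ every solution of (2) of mass $s$ with $0\le f\le\bar G$ satisfies*

$$\|f(t)-F_{\beta(s)}\|_1\le Ce^{-\lambda_0t}.$$

*Proof.* Let $\beta=\beta(s)$ and $\bar\beta=(1+\beta)/2$, and take $K\ge2\sup F_{\bar\beta}$. Define

$$z=\frac f{(1+f)M},\qquad\zeta=\min(z,\bar\beta),\qquad w=(f-F_{\bar\beta})_+,\qquad W=\iint w.$$

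Then $f=F_\zeta+w$. Put $\pi_b=\partial_bF_b=(1+F_b)^2M$, so that $M\le\pi_b\le CM$ for $0\le b\le\bar\beta$. We write $\|\cdot\|$ for the norm of $L^2(M\,dx\,dp)$ and $\|\cdot\|_2$ for that of $L^2(\mathbb T^3)$.

On $\{z\le\bar\beta\}$ we have $f=F_z$ and $\nabla_pf+p\,h_K(f)=\pi_z\nabla_pz$. There, (2) reads

$$\pi_z\partial_tz+(1+2F_z)\pi_z\,p\cdot\nabla_xz=\operatorname{div}_p(\pi_z\nabla_pz)+\nu\operatorname{div}_x(\pi_z\nabla_xz).\tag{10}$$

**Step 1: a truncated entropy.** Let

$$H=\iint\int_\beta^\zeta(b-\beta)\pi_b\,db+(\bar\beta-\beta)W\ \asymp\ \|\zeta-\beta\|^2+W.$$

The density of $H$ is a function of $(f,p)$ whose derivative in $f$ is $\zeta-\beta$. The transport term therefore contributes an $x$-divergence, and

$$H'=-D,\qquad D=\iint q,\qquad q=\pi_\zeta\big(|\nabla_p\zeta|^2+\nu|\nabla_x\zeta|^2\big).\tag{11}$$

Let $\xi(t,x)=\int\zeta M\,dp/\int M\,dp$. The Gaussian Poincaré inequality gives $\|\zeta-\xi\|^2\le D$.

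**Step 2: spatial oscillations.** Set $e(p)=p/\sqrt{1+r^2}$ and

$$U_b=\int_0^b(\bar\beta-\sigma)\pi_\sigma\,d\sigma,\qquad V_b=\int_0^b(\bar\beta-\sigma)(1+2F_\sigma)\pi_\sigma\,d\sigma .$$

These functions are radial in $p$, and Lipschitz in $b\in[0,\bar\beta]$ with constant $CM(p)$. Multiply the equation by $\bar\beta-\zeta$, which vanishes where $z\ge\bar\beta$. By (10), we obtain on the whole phase space

$$\partial_tU_\zeta+p\cdot\nabla_xV_\zeta=\operatorname{div}_p\big((\bar\beta-\zeta)\pi_\zeta\nabla_p\zeta\big)+\nu\Delta_xU_\zeta+q .$$

The moments $u=\int U_\zeta\,dp$ and $j=\int e\,U_\zeta\,dp$ are uniformly bounded. They satisfy

$$\partial_tu+\operatorname{div}A=\nu\Delta u+Q_0,\qquad\partial_tj+\operatorname{div}S=\nu\Delta j+J+Q_1,$$

where

$$A=\int pV_\zeta\,dp,\qquad S=\int e\otimes p\,V_\zeta\,dp,\qquad J=-\int(\bar\beta-\zeta)\pi_\zeta(\nabla_p\zeta\cdot\nabla_p)e\,dp,$$

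and $Q_0=\int q\,dp$, $Q_1=\int e\,q\,dp$. Put $R(b)=\int U_b\,dp$ and $\Pi(b)=\frac13\int e\cdot p\,V_b\,dp$. Comparing $\zeta$ with $\xi$, and using radial symmetry and Cauchy–Schwarz, we get

$$\|u-R(\xi)\|_2+\|j\|_2+\|A\|_2+\|S-\Pi(\xi)\mathrm{Id}\|_2+\|J\|_2+\nu\|\nabla j\|_2\le C\sqrt D,\qquad\|Q_i\|_1\le D.$$

Let $X^2$ be the variance of $R(\xi)$ over $\mathbb T^3$. We have $R'(b)\asymp\Pi'(b)\asymp\bar\beta-b$. So the variance of $\Pi(\xi)$ is at most $CX^2$, and its covariance with $R(\xi)$ is at least $X^2/C$.

Define mean-zero functions $\varphi,\chi$ and a corrector $I$ by

$$-\Delta\varphi=u-\int u\,dx,\qquad\Delta\chi=\operatorname{div}j,\qquad I=\int\nabla\varphi\cdot j\,dx.$$

Comparing $\zeta$ with $\beta$ gives $|I|\le C\|\zeta-\beta\|^2\le CH$. The operator $\nabla\Delta^{-1}$ has an integrable kernel, so $\|\nabla\varphi\|_\infty+\|\chi\|_\infty\le C$. Also $\|\varphi\|_{H^2}\le C(X+\sqrt D)$ and $\|\nabla\chi\|_2\le\|j\|_2$. The moment equations give

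$$I'=\int\Big[\nabla^2\varphi:(S-\nu\nabla j)+\nabla\varphi\cdot(J+Q_1)+A\cdot\nabla\chi-\nu\,\Delta\varphi\operatorname{div}j+Q_0\chi\Big]dx .$$

The part $\Pi(\xi)\mathrm{Id}$ of $S$ contributes $\int\Pi(\xi)\Delta\varphi\le-X^2/C+CX\sqrt D$. Everything else is at most $C(X\sqrt D+D)$. Hence

$$I'\le-X^2/C+CD.\tag{12}$$

**Step 3: the mass constraint.** Let $\theta=R(\xi)-R(\beta)$, and let $\bar\theta$ be its mean. Because $\beta<\bar\beta$, the ratio $\theta/(\xi-\beta)$ lies between two positive constants. So $\int(F_\xi-F_\beta)\,dp=k\theta$ with $C^{-1}\le k(t,x)\le C$.

Mass conservation says that $\iint(F_\zeta-F_\beta)=-W$. Since $\|\theta-\bar\theta\|_2=X$, we get

$$\bar\theta\int k\,dx=-W+O(X+\sqrt D).$$

Using $0\le W\le s$, we conclude that

$$\|(\zeta-\beta)_+\|^2\le C(X^2+D),\qquad H\le C(X^2+D+W).\tag{13}$$

**Step 4: evaporation of the condensate.** Apply Lemma 2 with

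$$\Gamma=\bar G-F_{\bar\beta},\qquad\alpha=\frac{h_K(\bar G)-h_K(F_{\bar\beta})}{\bar G-F_{\bar\beta}}.$$

Its hypotheses hold uniformly in $K$, because Lemma 1(1) gives $\Gamma\ge\min(K/2,(1-\bar\beta)F_1)$. Define a radial function $\Phi$ by

$$\Phi'=-\psi_\Gamma\ \text{ on }[0,1],\qquad\Phi'\text{ affine on }[1,2],\qquad\Phi'=2r\ \text{ on }[2,\infty),\qquad\min\Phi=1.$$

Then $1\le\Phi\le C(1+r^2)$.

Since $f\le\bar G$, convexity gives $a\le\alpha$ on $\{w>0\}$. On that set, $\Delta\Phi-ar\Phi'$ is therefore at most $-1$ for $r<1$, at most $C$ for $1<r<2$, and at most $6-2r^2$ for $r>2$. On $\{w>0,\ 1<r<2\}$ we have $w\le\bar G\le C$ and $\zeta=\bar\beta$. By (4) and (13), $Z=\iint\Phi\,w\ge W$ satisfies

$$Z'\le-Z/C+C\|(\zeta-\beta)_+\|^2\le-Z/C+C(X^2+D).\tag{14}$$

**Step 5: conclusion.** Fix a small $\delta>0$ and let $\mathcal L=H+\delta I+\delta^2Z$, so that $\mathcal L\asymp H+Z$. By (11)–(14),

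$$\mathcal L'\le-(D+X^2+Z)/C\le-2\lambda_0\mathcal L$$

for some $\lambda_0>0$. Moreover $\mathcal L(0)\le C$, since $\int(1+r^2)\bar G\,dp\le C$. Finally, $\|f-F_\beta\|_1\le C\|\zeta-\beta\|+W$. ∎

## 6. Proof of Theorem A

### Compactness away from $p=0$

Put $\eta(s)=h_K(s)-s$, $Q(s)=\int_0^s\eta'h_K'$ and $\chi=r^4/(1+r^2)$. From $2\eta\eta''\le(\eta')^2$ and $s\eta'\le2\eta$ we obtain

$$Q\ge\eta+\tfrac23\eta\eta',\qquad\eta'h_K\le2\eta+\eta\eta'.$$

Also $r\chi'\ge2\chi$ and $\chi+|\Delta\chi|\le Cr^2$. Multiply (2) by $\chi\eta'(f^K)$. The drift term contributes

$$\iint\big[3\chi\eta'h_K-(3\chi+r\chi')Q\big]\le\iint\chi\,(3\eta'h_K-5Q)\le\iint\chi\big(\eta-\tfrac13\eta\eta'\big).$$

Consequently,

$$\frac d{dt}\iint\chi\eta(f^K)+\iint\chi\Big(2|\nabla_p\min(f^K,K)|^2+\tfrac13(\eta\eta')(f^K)\Big)\le C\iint r^2\eta(f^K).$$

Multiplying by $t$ and using (6) gives

$$\sup_{t\le T}\,t\iint\chi\eta(f^K)+\int_0^Tt\iint\chi\Big(|\nabla_p\min(f^K,K)|^2+(\eta\eta')(f^K)\Big)\le C_T.\tag{15}$$

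If $1\le\ell\le K$ and $s\ge\ell$, then $\eta(s)\ge\ell s$ and $\eta'(s)\ge2\ell$. So $h_K(f^K)$ is uniformly integrable on compact subsets of $\mathcal O=\{t>0,\ p\ne0\}$. For each $t>0$, the functions $f^K(t)$ are also uniformly integrable on compact subsets of $\{p\ne0\}$.

Translations in $x$ are controlled by $L^1$ contraction. Translations in $p$ are controlled by (15), since $(f^K-K)_+\to0$ in $L^1_{\rm loc}(\mathcal O)$. Thus $f^K$ is uniformly approximated in $L^1_{\rm loc}(\mathcal O)$ by its mollifications in $(x,p)$. By (2), each fixed mollification is bounded in $W^{1,1}_{\rm loc}(\mathcal O)$.

Along a subsequence, it follows that $f^K\to f$ and $h_K(f^K)\to f+f^2$ in $L^1_{\rm loc}(\mathcal O)$. Hence $f$ solves (1) in $\mathcal O$.

### Proof of (a)

For smooth $\varphi$ compactly supported in $\{p\ne0\}$, the equation now shows that $\iint\varphi f^K(t)$ converges locally uniformly in $t>0$. By (5), the same holds for continuous functions of $x+p$. Any bounded uniformly continuous $\varphi$ is the sum of $\varphi(x+p,0)$ and a function vanishing on $\{p=0\}$. Together with the moment bound (6), this gives narrow convergence $f^K(t)\rightharpoonup\mu_t$ for every $t>0$. The limit is narrowly continuous on $(0,\infty)$ and has mass $m$.

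By uniform integrability, $\mu_t$ has a density $f(t)$ on $\{p\ne0\}$. By (5), the image of $\mu_t$ under $(x,p)\mapsto x+p$ has the bounded density $e^{t\Delta}N[f_0]$. So the part of $\mu_t$ on $\{p=0\}$ has a bounded density $c(t,x)$, and (3) holds.

Apply (5) to $f^K$ and its translate by $k\in\mathbb T^3$. Lower semicontinuity of total variation gives

$$\|c(t,\cdot+k)-c(t)\|_\infty\le C_t\|f_0(\cdot+k,\cdot)-f_0\|_1.$$

Hence $c(t,\cdot)$ has a continuous representative.

If a nonnegative integrable function $g$ solves (2) classically up to a residual $\mathcal R\in L^1$, Kato's inequality gives

$$\|f^K(t)-g(t)\|_1\le\|f_0^K-g(0)\|_1+\int_0^t\|\mathcal R\|_1.\tag{16}$$

Take $0\le g\in C_c^\infty$, independent of time. Then $\|\mu_t-f_0\|_{TV}\le2\|f_0-g\|_1+C_gt$. So the initial datum is attained, and (a) is proved.

Inequality (16) also gives the consistency statement in the introduction. Suppose (1) has a bounded nonnegative $C^{1,2}$ solution $g\in C([0,T];L^1)$ with datum $f_0$ and $\Delta_xg\in L^1_{t,x,p}$. For large $K$ its residual is $-\nu\Delta_xg$, so $\mu_t=g(t)$ on $[0,T]$.

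### Proof of (b) and (c)

Take $\bar m$ from Proposition 3 and fix $t\ge1$. Put $s=m$ if $m<m_c$, and $s=m+e^{-t/6}$ if $m\ge m_c$. Let $g^K$ solve (2), with datum the convex combination of $\min(f^K(t),\bar G)$ and $\bar G$ that has mass $s$. Then $0\le g^K\le\bar G$, and

$$\|f^K(t)-g^K(0)\|_1\le2\|(f^K(t)-\bar G)_+\|_1+s-m.$$

By $L^1$ contraction and Propositions 3–5,

$$\limsup_{K\to\infty}\|f^K(2t)-G_s\|_1\le C(1+E)e^{-2\lambda t}.$$

Here $2\lambda=\min(\lambda_0,2/5)$ if $m<m_c$. If $m\ge m_c$, then $(s-m_c)^{-1/2}e^{-t/4}\le e^{-t/6}$, so we may take $2\lambda=1/6$.

By (5), $\|N[|f^K(2t+1)-G_s|]\|_\infty\le2\|f^K(2t)-G_s\|_1$. Also $G_s\rightharpoonup\mu^{(s)}$, by Lemma 1 when $s>m_c$ and trivially when $s<m_c$. For $0\le\varphi\in C(\mathbb T^3)$, lower semicontinuity therefore gives

$$\int\varphi(x+p)\,d|\mu_{2t+1}-\mu^{(s)}|\le C(1+E)e^{-2\lambda t}\|\varphi\|_1 .$$

Since $\mu^{(s)}-\mu^{(m)}=(s-m)\,dx\,\delta_0$, this proves (b) at all times at least $3$. For times in $[1,3]$, (b) follows from (3). Part (c) is immediate from (b) and the continuity of $c(t,\cdot)$. ∎

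## 7. Proof of Theorem B

Like Toscani [12], we use a virial argument. Our weight is adapted to the linearization at $F_1$. For radial $\phi$, let

$$\mathcal A\phi=\Delta\phi-h'(F_1)r\phi'=\frac{\big(r^{d-1}h(F_1)\phi'\big)'}{r^{d-1}h(F_1)}.$$

Expand $h$ around $F_1$ and complete the square. Wherever $\phi'>0$, this gives

$$\begin{aligned}f\Delta\phi-h(f)r\phi'&=\operatorname{div}(F_1\nabla\phi)+(f-F_1)\mathcal A\phi-r\phi'(f-F_1)^2\\&\le\operatorname{div}(F_1\nabla\phi)-(f-F_1)+\frac{(1+\mathcal A\phi)^2}{4r\phi'}.\end{aligned}\tag{17}$$

For $0<\varepsilon\le1$, define $\phi$ by $\phi(0)=0$ and

$$\phi'(r)=\frac{\int_r^\infty h(F_1(\sigma))\sigma^{d-1}d\sigma}{r^{d-1}h(F_1(r))}\quad(r\ge\varepsilon),\qquad\phi'(r)=\Lambda r\quad(r\le\varepsilon),$$

where $\Lambda$ makes $\phi'$ continuous. Since $h(F_1)\asymp r^{-4}$ near $0$, we have $C^{-1}\le\Lambda\le C\varepsilon^{3-d}$.

For $r>\varepsilon$ we have $\mathcal A\phi=-1$, and for $r<\varepsilon$ we have $|1+\mathcal A\phi|\le C\Lambda$. So the last term of (17) has integral at most $C\Lambda\varepsilon^{d-2}\le C\varepsilon$. The divergence term integrates to zero, because $r^{d-1}F_1\phi'$ vanishes at infinity and is $O(r^{d-2})$ at the origin.

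At infinity $\phi'\sim1/r$. Hence $\Delta\phi$ and $r\phi'$ are bounded, and $0\le\phi\le C_\varepsilon\log(1+r^2)$. For $d=3$ we have $\phi'\le Cr/(1+r^2)$, so $C_\varepsilon$ does not depend on $\varepsilon$.

Let $\vartheta$ be a smooth nonincreasing cutoff equal to $1$ near $0$. Since $f$ and $h(f)$ are integrable, testing (1) with $\vartheta(r/R)$ shows that mass is conserved. We may therefore test (1) with $\int_0^r\phi'(\sigma)\vartheta(\sigma/R)\,d\sigma$, which is constant for large $r$. Letting $R\to\infty$ and using (17),

$$0\le\iint\phi f(T)\le\iint\phi f(0)-(m-m_c-C\varepsilon)T .$$

Choose $\varepsilon$ with $C\varepsilon\le(m-m_c)/2$. ∎

The test function does not depend on $x$. So Theorem B also holds when the transport term is the usual $p\cdot\nabla_xf$.

## 8. Proof of Theorem C

Fix $\alpha>0$ such that $F+\alpha\le F^+$ on the ball $B(e_1,1)$. Fix nonzero smooth functions $\chi_0$ and $\psi$ with values in $[0,1]$, compactly supported in $B(0,1/2)$ and $(0,1)$ respectively. We will choose $\varepsilon$ small, and then $\ell$ small in terms of $\varepsilon$. Put $\chi(p)=\chi_0((p-e_1)/\varepsilon)$ and

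$$f_0=F+\alpha\chi(p)\psi(x_1/\ell)\qquad(0\le x_1<1).$$

Suppose that a bounded classical solution exists on $[0,\ell/\varepsilon]$, where $\ell/\varepsilon\le\min(T,1)$. Then $w=f-F$ satisfies

$$\partial_tw+p\cdot\nabla_x(aw)=\Delta_pw+\operatorname{div}_p(p\,aw),\qquad a=h'(F)+\kappa w.\tag{18}$$

Equivalently,

$$\mathcal Pw=(da+2\kappa\,p\cdot\nabla F)\,w,\qquad\mathcal P=\partial_t+h'(f)\,p\cdot(\nabla_x-\nabla_p)-\Delta_p .$$

The maximum principle, applied to $f-F$ and to $f-F^+$, gives $F\le f\le F^+$. So there is $\Lambda$, independent of $\varepsilon$ and $\ell$, such that $\tilde w=e^{-\Lambda t}w$ satisfies $\mathcal P\tilde w\le0$. We may assume $e^{\Lambda\ell/\varepsilon}\le2$.

**Confinement.** Let $B=B(e_1,\varepsilon)$. For $q\in\partial B$, compare $\tilde w$ with $C\varepsilon^{-2}(|p-q|^2+Ct)$ on $\mathbb T^d\times B(q,\varepsilon/2)$. For small $\ell$, this gives $\tilde w\le\varepsilon/4$ whenever $p\in\partial B$.

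Let $c_0=h'(F(e_1))$ and $\xi=x_1-c_0t$. There is a constant $C_1$, independent of $\varepsilon$ and $\ell$, such that

$$|p_1h'(f)-c_0|<C_1\varepsilon\qquad\text{whenever }p\in B\text{ and }w\le2\varepsilon .$$

We claim that $\tilde w<\varepsilon(1+t)/2$ on

$$\Sigma=\{\ell+C_1\varepsilon t\le\xi\le1-C_1\varepsilon t,\ p\in\bar B\}.$$

At a first point of equality we would have $t>0$, $p\in B$, $w\le2\varepsilon$, $\nabla_p\tilde w=0$ and $\Delta_p\tilde w\le0$. The backward direction $-(1,h'(f)p)$ in $(t,x)$ points into $\Sigma$. Hence $(\partial_t+h'(f)p\cdot\nabla_x)\tilde w\ge\varepsilon/2$ at that point, which contradicts $\mathcal P\tilde w\le0$. Thus $w\le2\varepsilon$ on $\Sigma$.

**The centre of mass moves too fast.** The complementary strip $S_t=\{-C_1\varepsilon t<\xi<\ell+C_1\varepsilon t\}$ has width $O(\ell)$. The flux of $w$ through its moving ends is $O(\varepsilon^2)$ for $p\in B$. Write

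$$\langle u\rangle=\frac{\int_{S_t}\int u\chi\,dp\,dx}{\int\chi\,dp}.$$

From (18),

$$\frac d{dt}\langle w\rangle=O(\varepsilon^2)+O_\varepsilon(\ell),\qquad\frac d{dt}\langle\xi w\rangle=\kappa\langle w^2\rangle+O(\varepsilon\ell)+O_\varepsilon(\ell^2).$$

Initially, $\langle w\rangle$ is a fixed positive multiple of $\ell$. For small $\varepsilon$ and $\ell$, the first identity gives $\langle w\rangle\ge\ell/C$ up to time $\ell/\varepsilon$. By Cauchy–Schwarz, $\langle w^2\rangle\ge\ell/C$. The second identity then shows that $\kappa\langle\xi w\rangle$ increases by at least $\ell^2/(C\varepsilon)$. But $|\langle\xi w\rangle|\le C\ell^2$, which is a contradiction for small $\varepsilon$. ∎
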